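# Long-time expansion of a disordered Bose–Einstein condensate: a proof that interactions destroy dynamical localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive rigorous lower bounds on the spreading of a condensate governed by the one-dimensional continuum Gross–Pitaevskii equation. In Gaussian correlated disorder, every state released at rest spreads with upper exponent $\alpha\ge 3/8$ for almost every interaction strength. This includes single Anderson modes, which are stationary without interactions. In speckle disorder, all position moments above the second are unbounded. For the ground state of a harmonic trap we obtain $\alpha\ge1/2$ in both types of disorder, again for almost every interaction strength during the expansion, which excludes subdiffusion. Neither the disorder nor the interaction needs to be small.

## I. Introduction

Disorder suppresses quantum transport by making the eigenstates, the Anderson modes, decay exponentially [1]. Expanding Bose–Einstein condensates have made localized density profiles directly visible [2,3]. Whether localization survives the interaction between the atoms is a long-standing question, even within the Gross–Pitaevskii equation (GPE) [4].

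Most work concerns lattices, where simulations find a width $\Delta x\propto t^\alpha$ with $\alpha=1/6$ or $1/4$ [5]. Rigorous results point in the opposite direction. They provide special localized solutions [6], confinement for long but finite times [7,8], and, for chains without linear hopping, a peak height that decays more slowly than any power [9]. We know of no published proof that the cubic nonlinearity makes an Anderson mode spread.

Numerical studies of the continuum GPE also report spreading [10,11]. Donsa *et al.* [11] followed the expansion well beyond experimental times, found a running exponent $\alpha\approx0.4$–$0.5$, and took their data as evidence that interactions destroy localization. They identified the nonresonant excitation of high-lying modes as an important mechanism. The limit $t\to\infty$ remained out of reach.

Here we prove delocalization, in the sense of unbounded position moments, for both disorder models of Ref. [11]. Fast atoms cross enormous distances in a smooth potential, so a confined solution must contain extraordinarily little weight at high frequencies. We show that the interaction generates more than is allowed. Leakage through high harmonics is familiar when a continuous spectrum carries the radiation away [12]. Our argument makes no assumption about the spectral type.

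Section II defines the system. Section III states the theorem and derives it from three propositions, and Sec. IV converts it into spreading exponents. We conclude in Sec. V. Appendices A–D contain the technical proofs.

## II. System and observables

In suitable units the GPE is
$$i\partial_t\psi=H\psi+g|\psi|^2\psi,\qquad H=-\partial_x^2+V(x).\tag{1}$$
The initial state $\psi_0$ is real, normalized and of finite energy. For every real $g$, the conservation laws give a global solution with $\sup_t\|\psi\|_{H^1}<\infty$ [13]. Since $\psi_0$ is real, $\psi(x,-t)=\overline{\psi(x,t)}$.

We assume that $V\ge0$ on the real axis and that $V$ is entire. For some $b>0$, $\rho\ge1$, $0\le\kappa\le1$ and every $\varepsilon>0$, we require
$$|V(x+iy)|\le C_\varepsilon\,[\ln(e+|x|)]^{\kappa}\,e^{(b+\varepsilon)|y|^\rho},\tag{2}$$
$$\limsup_{r\to\infty}r^{-\rho}\ln M(r)=b,\qquad M(r)=\max_{|z|\le r}|V(z)|.\tag{3}$$
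Appendix A verifies these conditions for the models of Ref. [11], taken on the whole line.

- *Gaussian correlated disorder:* $V=\mathrm{const}+\sum_jA_je^{-(x-x_j)^2/2\sigma^2}$, with equidistant $x_j$ and bounded $A_j$. Every nonzero realization qualifies, with $\rho=2$ and $\kappa=0$.
- *Repulsive speckle:* $V=V_0|\mathcal E|^2$ with $V_0>0$, where $\mathcal E(x)=\int_{-1/\sigma}^{1/\sigma}e^{ikx}\,d\mathcal W(k)$ and $d\mathcal W$ is complex white noise. Almost every realization qualifies, with $\rho=\kappa=1$.

We abbreviate
$$y_n=\Big(\frac{2\ln n}{b}\Big)^{1/\rho},\qquad \vartheta=\Big(1-\frac\kappa2\Big)^{1/\rho},\qquad s_*=1+\frac1{4\vartheta^2}\le 2.$$
Thus $s_*=5/4$ for Gaussian correlated disorder and $s_*=2$ for speckle.

Our observables refer to a single realization and are measured from the release point:
$$\langle|x|^q\rangle_t=\int|x|^q|\psi|^2dx,\qquad \Delta x=\langle x^2\rangle_t^{1/2},\qquad \alpha=\limsup_{t\to\infty}\frac{\ln\Delta x}{\ln t}.$$
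We call a solution *$s$-confined* if, for some $a>1$ and some $C$,
$$\int_{|x|>R}|\psi(x,t)|^2dx\le CR^{-s}\qquad(R\ge1,\ |t|\le R^a).\tag{4}$$

## III. Scenarios for the expansion

We consider three classes of initial states. Disorder and interactions act at all times, and $\psi_0$ is held fixed when $g$ varies.

**Theorem.** *Assume (2) and (3).*

1. *If $\psi_0$ is not $C^\infty$, then for every $g$ the solution is not $s$-confined for any $s>1$.*
2. *If $\psi_0$ does not extend to an entire function, the same holds for Lebesgue almost every $g$.*
3. *For arbitrary $\psi_0$ and almost every $g$, the solution is not $s$-confined for any $s>s_*$.*

The first step turns a hypothesis about infinite times into a statement about $t=0$. Let $P_n(x,g)=(i\partial_t)^n\psi(x,0)$.

**Proposition 1** (Appendix B). *Let $1\le s_0\le2$, and let $\psi$ be $s$-confined with $s>s_0$. Then $\psi$ is smooth, and there is $p>2\vartheta\sqrt{s_0-1}$ such that, for every $X$,*
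$$|P_n|+|\partial_xP_n|\le C_X\frac{(2n)!}{(p\,y_n)^{2n}}\qquad(|x|\le X,\ n\ge2).\tag{5}$$

For smooth $\psi_0$, Eq. (1) makes $P_n$ a polynomial in $g$ of degree at most $n$. Write $P_n=f_n+gh_n+O(g^2)$. Then $f_n=H^n\psi_0$, $h_0=0$, and
$$h_{n+1}=Hh_n+S_n,\qquad S_n=\sum_{i+j+l=n}\frac{n!\,(-1)^l}{i!\,j!\,l!}\,f_if_jf_l.\tag{6}$$
In particular, $h_1=\psi_0^3$.

**Proposition 2** (Appendix C). *Let $p_0\ge0$. Suppose that the couplings for which (5) holds with some $p>p_0$ do not form a null set. Then $\psi_0$ is real analytic and, for some $p>p_0$,*
$$|f_n(0)|+|f_n'(0)|+|h_n(0)|+|h_n'(0)|\le C\frac{(2n)!}{(p\,y_n)^{2n}}\qquad(n\ge2).\tag{7}$$

**Proposition 3** (Appendix D). *If a real analytic $\psi_0\not\equiv0$ satisfies (7) with $p>0$, then $\psi_0$ is entire and $p\le1$.*

### A. Release from a box

Part 1 is the smoothness statement of Proposition 1 with $s_0=1$. It applies to the ground state between hard walls, whose slope jumps at the walls.

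### B. Release from a harmonic trap

If part 2 failed, the three propositions with $s_0=1$ and $p_0=0$ would make $\psi_0$ entire. This proves part 2.

It applies to the trapped ground state, which solves $\psi_0''=(\omega^2x^2-\mu_0)\psi_0+g_0\psi_0^3$ with $g_0>0$. To see this, suppose that $\psi_0$ is entire. Let $z_1$ maximize $(R-|z|)|\psi_0(z)|$ on $|z|\le R$, and put $d=R-|z_1|$. Cauchy's estimate on a disc of radius $d/2$ gives $|\psi_0''(z_1)|\le16|\psi_0(z_1)|/d^2$. The equation then gives $d^2|\psi_0(z_1)|^2\le CR^4$. Hence $|\psi_0|\le CR$ for $|z|\le R/2$, so $\psi_0$ is a polynomial and cannot be normalized.

### C. Release of an Anderson mode or any other state

For $s_0=s_*$ we have $2\vartheta\sqrt{s_0-1}=1$. If part 3 failed, Propositions 1 and 2 would give (7) with $p>1$, contradicting Proposition 3. This completes the proof of the theorem. ∎

This scenario isolates the role of interactions. In the first two, fast atoms are already present in $\psi_0$. An exponentially localized eigenstate of $H$, by contrast, is stationary at $g=0$ and is $s$-confined for every $s$. Such modes are known to exist for random sums of single-site potentials, including the Gaussian correlated model [14]. The example also shows that "almost every" cannot be replaced by "every" in part 3.

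## IV. Spreading and localization

Set $s_0=1$ in parts 1 and 2, and $s_0=s_*$ in part 3. Suppose that $\langle|x|^q\rangle_t\le C(1+t)^{q-s}$ for some $q\ge s>s_0$. By Chebyshev's inequality, the left side of (4) is at most $CR^{a(q-s)-q}$. For $a$ close to 1 this contradicts the theorem. Therefore
$$\sup_{t\ge0}\ (1+t)^{s-q}\,\langle|x|^q\rangle_t=\infty\qquad(q\ge s>s_0).\tag{8}$$
When finite, $\Delta x$ is Lipschitz in $t$ by the $H^1$ bound. The case $q=2$ thus gives $\alpha\ge1-s_0/2$.

| Initial state | Couplings | Gaussian correlated | Speckle |
|---|---|---|---|
| Box ground state | all | $\alpha\ge1/2$ | $\alpha\ge1/2$ |
| Trap ground state | almost all | $\alpha\ge1/2$ | $\alpha\ge1/2$ |
| Any real state, including Anderson modes | almost all | $\alpha\ge3/8$ | all moments $q>2$ unbounded |

The bound $3/8$ exceeds both lattice exponents of Ref. [5], so those laws cannot describe the generic asymptotic width in this continuum model. For generic coupling, a running exponent below $1/2$ after release from a trap cannot persist. In every case, Eq. (8) shows that the growth exponent of $\langle|x|^q\rangle^{1/q}$ is at least $1-s_0/q$, which approaches the ballistic value for large $q$.

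## V. Summary and conclusions

Arbitrarily weak generic interactions destroy dynamical localization in the continuum GPE with Gaussian correlated or speckle disorder. The unbounded spreading suggested by Ref. [11] is thereby established, with explicit exponents.

The results have the following limits.

- The bounds hold along a sequence of times, for individual realizations. We give no onset time and do not claim optimal exponents.
- The exceptional couplings are not identified. For the harmonic trap, we have not decided the single value $g=g_0$.
- A small fraction of the atoms suffices to satisfy (8). Whether the central peak dissolves, as the growing localization length of Ref. [11] suggests, remains open.

## Appendix A: Properties of the disorder

*Gaussian correlated disorder.* Equation (2) holds term by term with $b=1/2\sigma^2$. Taking $x_j=j\,\delta x$, we have
$$e^{-by^2}[V(iy)-\mathrm{const}]=\sum_jA_je^{-bx_j^2}e^{2ibx_jy}.$$
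This is a nonzero periodic function of $y$, which gives (3).

*Speckle.* Here $V(z)=V_0\,\mathcal E(z)\overline{\mathcal E(\bar z)}$ and $b=2/\sigma$. By Cauchy's formula, the maximum of $|\mathcal E|$ over a unit square at height $y$ has a Gaussian tail on the scale $e^{b|y|/2}$. The Borel–Cantelli lemma gives $|\mathcal E|^2\le C\ln(e+|z|)\,e^{b|y|}$ almost surely, hence (2). For integers $l\ge1$, the variance of $\mathcal E(\pm il)$ is at least $ce^{bl}/l$. The event $|\mathcal E(\pm il)|^2<e^{bl}/l^3$ therefore has probability $O(l^{-2})$, and Borel–Cantelli gives (3).

The next lemma quantifies the transparency of the disorder by a complex WKB argument [15].

**Lemma 1.** *Fix $\varepsilon>0$ and let $k_0(\ell)=(1+\varepsilon)\ell/(2\vartheta y_\ell)$. Let $\ell$ be large and $k\ge k_0(\ell)$. On $|x|\le e^\ell$ we then have $V\le k^2$, and for every solution of $Hu=k^2u$ the quantity $|u'|+k|u|$ varies by at most an absolute factor.*

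*Proof.* Choose a small $\eta$ with $(1+\varepsilon)(1-\eta)^2>1$, and put $Y=(1-\eta)\vartheta y_\ell$. On the rectangle $|\mathrm{Re}\,z|\le e^\ell+2$, $0\le\mathrm{Im}\,z\le Y$, Eq. (2) gives $|V|\le C\ell^{2-c}\le\eta k^2$.

For integer $j$, solve $w_j'=V-2ikw_j-w_j^2$ with $w_j(j+iY)=0$. Along downward rays within $45^\circ$ of the vertical, $|w_j|$ grows at rate at most $\eta k^2-\sqrt2k|w_j|+|w_j|^2$. Hence $|w_j|\le\eta k$ in this sector of the rectangle.

The difference $w_j-w_{j+1}$ has logarithmic derivative $-(2ik+w_j+w_{j+1})$. Integrating down from $j+1+i(Y-1)$ gives
$$|w_j-w_{j+1}|(j+1)\le2\eta k\,e^{-2(1-\eta)k(Y-1)}\le ke^{-\ell}.$$
For real $u$, the quantity $|u'-(ik+w_j)u|^2/(k+\mathrm{Im}\,w_j)$ is constant on $[j,j+1]$, as differentiation shows. It is comparable to $(u'^2+k^2u^2)/k$. Passing from $j$ to $j+1$ changes it by a factor $1+O(e^{-\ell})$, and there are $O(e^\ell)$ such steps. ∎

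## Appendix B: Confinement implies regularity in time

We treat $x$ as the evolution variable and estimate $\psi_n=\partial_t^n\psi$ on nested domains, a technique due to Morrey and Nirenberg [16]. A related link between spatial decay and regularity in time appears in Ref. [17].

### 1. Domains and an initial bound

Fix a large $Q$, to be specified below. For a large integer $N$ put $A=(\ln N)^4$. For $R\in\{A,QA,Q^2A,\dots\}$ and $0\le d\le1$, let
$$\Omega(R,d)=\Big\{\frac{(1+d)R}{2Q}\le|x|\le R,\quad |t|\le(2-d)AR\Big\}.$$
The lower limit on $|x|$ is dropped when $R=A$. Constants $C$ are independent of $N,n,R,d$, and $o(1)$ refers to $N\to\infty$, uniformly in $n\le N$, $R$ and $d$.

There are $\delta>s_0/2$ and $c_1\ge1$ such that
$$R^{-1/2}\|\psi\|_2+R^{-1/6}\|\psi\|_6\le A^{c_1}R^{-\delta}.\tag{B1}$$
The norms are space-time norms on $\Omega(R,0)$, extended to $|t|\le3AR$.

For $R\le A^{2/(a-1)}$, and for $R=A$, this follows from the $H^1$ bound. For larger $R$, Eq. (4) applies. Let $v=\chi(x/R)\psi$, where $\chi$ is a smooth annular cutoff. Then
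$$\|v\|_{L^2_x}\le CR^{-s/2},\qquad \|(i\partial_t+\partial_x^2)v\|_{L^2_x}\le C(R^{-s/2}\ln R+R^{-1}).$$
Apply the Strichartz inequality [13],
$$\|v\|_{L^6_{x,t}}\le C\big(\|v(t_0)\|_{L^2_x}+\|(i\partial_t+\partial_x^2)v\|_{L^1_tL^2_x}\big),$$
on time intervals of length $R^{-\eta}$. Summing sixth powers gives
$$R^{-1/6}\|v\|_6\le CA^{1/6}R^{\eta/6}(R^{-s/2}+R^{-1-\eta}).$$
Since $s>s_0$ and $s_0\le2$, a small $\eta>0$ yields (B1).

### 2. A local estimate

Fix a small $\varepsilon>0$. For $1\le n\le N$ and $d>0$, set
$$W=A^{2c_1+1},\qquad K=\frac{W^3+n/\sqrt A}{d^2},\qquad d'=d\Big(1-\frac1{2n}\Big),$$
and $k=\max\{K,k_0(\ln QR)\}$. With norms on $\Omega(R,d)$, define
$$Z_n(R,d)=R^{-1/2}\big(K\|\psi_n\|_2+\|\partial_x\psi_n\|_2\big)+WR^{-1/6}\|\psi_n\|_6 .$$
We claim that
$$Z_n(R,d)\le C_0Z_n(QR,d)+o(1)Z_n(R,d')+CR^{1/2}\|\partial_t^n(|\psi|^2\psi)\|_2+I_n,\tag{B2}$$
$$I_n=CA^{c_1}R^{-\delta}\,k\,[(1+2\varepsilon)k^2]^n.$$
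Here $C_0$ is independent of $Q$, and the $L^2$ norm in (B2) is taken on $\Omega(R,d')\cup\Omega(QR,d)$.

Choose a cutoff $\zeta=\zeta_1(t)\zeta_2(x)\zeta_3(x)$ that is supported in this union and equals 1 on $\Omega(R,d)$.

- The time cutoff $\zeta_1$ varies over a length $w_1=dAR/2n$. It obeys $|\zeta_1'|\le C/w_1$ and $|\zeta_1^{(j)}|\le(Cn/w_1)^j$ for $j\le n$. Convolving an indicator with one bump of width $w_1/2$ and $n$ bumps of width $w_1/2n$ achieves this.
- The inner cutoff $\zeta_2$ varies over a length $w=dR/(8nQ)$, at distance $w$ from $\Omega(R,d)$. It is absent when $R=A$. Note that $Kw\ge\sqrt A/(8Qd)$.
- The outer cutoff $\zeta_3$ varies on $QR/2\le|x|\le QR$.

Put $u=\zeta\psi_n$ and write $(i\partial_t-H)u=F_{\rm in}+F$, where $F_{\rm in}$ collects the terms containing derivatives of $\zeta_2$. Then
$$\|F_{\rm in}\|_2\le Cw^{-1}R^{1/2}Z_n(R,d').$$
The quantity $(QR)^{1/2}\|F\|_2$ is bounded by the first three terms of (B2). Indeed, $\zeta_3$ contributes an absolute multiple of $Z_n(QR,d)$, and the contribution of $\zeta_1'$ carries the factor $Qn/(dAK)\le Q/\sqrt A$.

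Let $\tau$ be the frequency, so that $i\partial_t\to\tau$. Let $\Pi$ be a smooth multiplier equal to 1 for $|\tau|\le k^2$ and to 0 for $|\tau|\ge(1+\varepsilon)k^2$.

*High frequencies.* For $\tau\ge k^2$, integrate $\hat u''+(\tau-V)\hat u=\hat F_{\rm in}+\hat F$ inward from $x=\pm QR$, where $u$ vanishes. By Lemma 1 the kernel obeys $|\tau|^{1/2}|G|+|\partial_xG|\le C$. The path to $\Omega(R,d)$ does not meet the support of $F_{\rm in}$.

For $\tau\le-k^2$, use the resolvent, setting $V=0$ for $|x|>QR$. Since $0\le V\le|\tau|$, comparison with the free kernel and the resolvent identity give $|\tau|^{1/2}|G|+|\partial_xG|\le Ce^{-k|x-x'|/2}$.

Let $u_>=(1-\Pi)u$. At every $x$ of $\Omega(R,d)$, the theorems of Plancherel and Minkowski give
$$\|\partial_xu_>\|_{L^2_t}+\||\partial_t|^{1/2}u_>\|_{L^2_t}\le C\big[(QR)^{1/2}\|F\|_2+e^{-Kw/2}w^{1/2}\|F_{\rm in}\|_2\big],$$
with an absolute constant. The last term is $o(1)Z_n(R,d')$, because $e^{-\sqrt A/(16Qd)}(N/d)^{1/2}\to0$. The left side dominates $K\|u_>\|_{L^2_t}$. It also dominates $cW\|u_>\|_{L^6_t}$, by $\dot H^{1/3}\subset L^6$ and $k\ge W^3$. Integration over $|x|\le R$ bounds the contribution of $u_>$ to $Z_n$.

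*Low frequencies.* Use
$$\zeta\psi_n=\sum_j\binom nj(-1)^j\partial_t^{n-j}(\psi\,\partial_t^j\zeta).$$
Since $Cn/w_1\le\varepsilon k^2$, Bernstein's inequality gives
$$\|\Pi u\|_r\le C[(1+2\varepsilon)k^2]^n\|\psi\|_{L^r(\mathrm{supp}\,\zeta)},\qquad r=2,6.$$
Pairing the equation with $\Pi u$ and using $V\ge0$ gives $\|\partial_x\Pi u\|_2\le2k\|\Pi u\|_2+\|F+F_{\rm in}\|_2/k$. Together with (B1), these bounds prove (B2).

### 3. Induction on the order

Put $\beta=\frac12-\varepsilon$ and $\gamma=\delta-\frac12-\varepsilon>0$. Define
$$\Lambda(\ell)=W^{16}+(1+3\varepsilon)\frac{k_0(\ell)^2}{\gamma\ell},\qquad \Gamma_n(\ell)=\sup_{v\ge0}e^{-\beta v}\Lambda(\ell+v)^n,$$
$$B_n(R,d)=d^{-6n}R^{-1/2}\frac{n!}{(n+1)^2}\,\Gamma_n(\ln R).$$
The function $\Lambda$ increases for $\ell\ge\ln A$. The definitions therefore give
$$\Gamma_i\Gamma_j\le\Gamma_{i+j},\qquad B_n(QR,d)\le Q^{-\varepsilon}B_n(R,d),\qquad B_n(R,d')\le64B_n(R,d).$$
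Choose $Q$ so that $C_0Q^{-\varepsilon}\le1/4$. We show that $Z_n\le B_n$ for all large $N$ and $1\le n\le N$.

First, $I_n\le B_n/4$. Write $\ell=\ln R$ and distinguish two cases.

- If $k>K$, then $\ell\ge A$ and $(1+2\varepsilon)k^2\le\gamma\ell\Lambda(\ell)$. Use $(\gamma\ell)^ne^{-\gamma\ell}\le n!$. The remaining factor $R^{-\varepsilon}$ absorbs $CA^{c_1}k(n+1)^2$.
- If $k=K$, use $\Gamma_n\ge e^{-n}\Lambda(\ell+n)^n$ and $\Lambda(\ell+n)\ge W^{16}+cn/\ln^2N$. Then $I_n/B_n\le W^4(n+1)^3\Theta^n$, where $\Theta=C(W^6+n^2/A)/[n\Lambda(\ell+n)]$. We have $\Theta\le W^{-5}$ for $n\le W^{10}$ and $\Theta\le1/2$ for all $n\le N$. The ratio is thus $o(1)$.

Now assume the claim at orders below $n$, and let $Y=\sup_{R,d}Z_n/B_n$. Expand the nonlinear term by Leibniz's rule and apply Hölder's inequality with three $L^6$ norms. An undifferentiated factor costs at most $A^{c_1}R^{-1/2}$ in the normalized norm, by (B1). At least one factor is differentiated and gains $1/W$. Since
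$$\sum_{i+j+l=n}[(i+1)(j+1)(l+1)]^{-2}\le C(n+1)^{-2},$$
the nonlinear term in (B2) is at most $CA^{2c_1}W^{-1}\max(1,Y)B_n$. Hence
$$Y\le\big(\tfrac14+o(1)\big)Y+\tfrac14+o(1),$$
and $Y\le1$ provided that $Y$ is finite.

To establish finiteness, and the existence of $\psi_n$, replace one time derivative by a difference quotient of step $h$ and mollify in time on a scale $h'\ll h$. The corresponding $Y$ is finite. For $n\ge2$ this follows from the induction hypothesis with a larger $N$, whose domains cover the shifted ones. For $n=1$ it follows from (B1) and Eq. (1), which bounds the second $x$ derivative of the mollified function.

The proof of (B2) applies unchanged to these regularizations. At fixed $h$ the nonlinear term is already bounded, so $Y$ is bounded independently of $h'$. After $h'\to0$, the top-order nonlinear term is absorbed as above, and the lower-order terms are bounded independently of $h$. Letting $h\to0$ gives $Y<\infty$.

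### 4. Conclusion

We have $\Lambda(\ell)=W^{16}+c_2\ell/y_\ell^2$ with $c_2=(1+3\varepsilon)(1+\varepsilon)^2/(4\gamma\vartheta^2)$, and $W$ is a power of $\ln N$. In the supremum defining $\Gamma_N(\ln A)$, arguments below $N/\ln^3N$ give $\Lambda=o(N/y_N^2)$. Larger arguments have $y_\ell\ge(1-o(1))y_N$. By Stirling's formula,
$$N!\,\Gamma_N(\ln A)\le N!\Big[\frac{(1+o(1))c_2N}{e\beta y_N^2}\Big]^N=(2N)!\Big[\frac{(1+o(1))c_2}{4\beta y_N^2}\Big]^N .$$
As $\varepsilon\to0$, we have $4\beta/c_2\to4\vartheta^2(2\delta-1)>4\vartheta^2(s_0-1)$.

Equation (1) controls $\partial_x^2\psi_n$ for $n<N$. Sobolev embedding on $\Omega(A,1)$ therefore bounds $P_{N-2}$ and $\partial_xP_{N-2}$ by $A^CN!\,\Gamma_N(\ln A)$. This proves (5). The domains $\Omega(A,1)$ exhaust the plane, and repeated use of Eq. (1) gives smoothness in $x$. ∎

## Appendix C: Expansion in the interaction strength

We use the Remez inequality [18]. If a polynomial of degree $D$ is bounded by 1 on a measurable subset $E$ of an interval $J$, then it is bounded by $(4|J|/|E|)^D$ on $J$.

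Fix $X$. The couplings in question lie in a countable union of compact sets, on each of which (5) holds with fixed $p>p_0$ and fixed $C_X$. One of these sets, $E$, has positive measure. Choose an interval $J$ containing $E$ and a neighborhood of 0.

The Remez inequality gives $|H^n\psi_0|\le C^{n+1}(2n)!$ on $[-X,X]$. By the Kotake–Narasimhan theorem [19], such bounds on the iterates of a second-order elliptic operator with analytic coefficients imply analyticity. Thus $\psi_0$ is real analytic.

To preserve the value of $p$, we must lower the degree. For small $r$, the Taylor series of $\psi_0$ and $V$ at 0 are majorized by $\gamma_0/(r-x)$, with $\gamma_0\ge1$, and by $C/(r-x)^2$. Let $g$ be complex with $|g|\le n$. By Eq. (1), the functions $P_m/m!$ with $m\le n$ are majorized by $\gamma_m(r-x)^{-2m-1}$, where
$$\gamma_{m+1}=Cn\sum_{i+j+l=m}\gamma_i\gamma_j\gamma_l .$$
The generating function solves $\gamma=\gamma_0+Cnt\gamma^3$, so $\gamma_m\le\gamma_0(C'n)^m$. Hence $P_n$ and $\partial_xP_n$ at $x=0$ are at most $C^n(2n)!$ for $|g|\le n$. Their coefficients of $g^j$ are at most $C^n(2n)!\,n^{-j}$.

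Truncate these polynomials at degree $D=\lceil n/\sqrt{\ln n}\,\rceil$. On $J$ the error is at most $(2n)!\,e^{-n\sqrt{\ln n}/2}$ for large $n$, which is negligible compared with (5). The Remez inequality extends (5) from $E$ to $J$ at a cost $C^D=e^{o(n)}$. Markov's inequality [18] bounds the $g$ derivative at a further cost $CD^2$. Evaluating at $g=0$ and decreasing $p$ slightly gives (7). ∎

## Appendix D: Growth in the complex plane

The idea is that (7) with $p>1$ forces the logarithmic derivative of $\psi_0$ to be close to $\pm\sqrt V$ at suitable complex points. It imposes the same requirement on $\psi_0^3$, and the two are incompatible. The local analysis is in the spirit of Wiman–Valiron theory [20].

### 1. Upper bound

For small $\varepsilon>0$, define $m(r)$ by
$$2\ln m(r)=\sup_{r'\ge0}\big[\ln M(r')+b(r^\rho-r'^\rho)-\varepsilon|r^\rho-r'^\rho|\big].$$
Then $m^2\ge M$, and $2\ln m$ has slope between $b-\varepsilon$ and $b+\varepsilon$ as a function of $r^\rho$. The supremum is attained, and $m^2=M$ at every maximizer $r'$. These contact points are unbounded, since otherwise $\ln M\le(b-\varepsilon)r^\rho+C$, contrary to (3).

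Put $\varrho(r)=r^{1-\rho}$ and $L(r)=m(r)\varrho(r)$. Then $\int_0^rm\le CL(r)$ for large $r$.

The recursion (6) is a system of ordinary differential equations:
$$f_n''=Vf_n-f_{n+1},\qquad h_n''=Vh_n-h_{n+1}+S_n .$$
Let $r_1=(1+\varepsilon)r$. By (7), all data at 0 are at most $D(2n)!/r_1^{2n+2}$ for some finite $D=D(r)\ge1$. For $0\le x\le r$ put
$$G_n(x)=\frac{(2n)!}{(r_1-x)^{2n+1}},\qquad E(x)=\exp\int_0^xm .$$
Then $G_n''=G_{n+1}$ and $(EG_n)''\ge m^2EG_n+EG_{n+1}$.

Thus $DEG_n$ majorizes the Picard series for $f_n$ along every ray. The series converges to a holomorphic solution in $|z|<r$. The system determines all Taylor coefficients from the data at 0, so this solution is $f_n$. Since $r$ is arbitrary, $\psi_0$ is entire.

Next,
$$\sum_{i+j+l=n}\frac{n!}{i!\,j!\,l!}(2i)!\,(2j)!\,(2l)!\le(2n)!\sum_{i+j+l=n}\frac{i!\,j!\,l!}{n!}\le C(2n)!.$$
Hence $|S_n|\le CD^3E^3G_n$ when $\varepsilon r\ge1$. Because $(E^3)''\ge9m^2E^3$, a constant multiple of $D^3E^3G_n$ majorizes $h_n$.

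Suppose from now on that $p>1$. Only orders with $py_n<r_1$ enlarge $D$, so
$$\ln D\le C\ln r\,\exp[\tfrac b2(r_1/p)^\rho]\le L(r)$$
for small $\varepsilon$ and large $r$. We obtain
$$|f_n(z)|+|h_n(z)|\le e^{CL(r)}\frac{(2n)!}{(\varepsilon r)^{2n}}\qquad(|z|\le r).\tag{D1}$$

### 2. A point where $\psi_0$ is controlled by an exponential

Fix a small $c_0>0$. Along any ray, let $e^{-J(r)L(r)}$ be the maximum of $|\psi_0|$ on the disc of radius $c_0\varrho(r)$ centered at distance $r$. We show that $J$ is bounded above.

Apply the three-circles theorem with radii $c_0\varrho$, $(\nu+1)\varrho$ and $2(\nu+1)\varrho$. The middle disc contains the disc belonging to $r'=r-\nu\varrho$, and (D1) controls the outer one. This gives
$$J(r)\le C\ln\nu\,\frac{L(r')}{L(r)}\max\{J(r'),0\}+C_\nu .$$
Since $L(r')/L(r)\le e^{-c\nu}$, the coefficient is below $1/2$ for a large fixed $\nu$. On bounded ranges of $r$, the function $J$ is bounded above because $\psi_0\not\equiv0$. Iteration gives $J\le C$, uniformly in the direction.

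Let $r\to\infty$ through contact points, and choose $|z_r|=r$ with $|V(z_r)|=m^2$. In the variable $\xi=m(z-z_r)$ we have $H=m^2(-\partial_\xi^2+v)$, where $|v(0)|=1$ and $|v|\le C$ on $|\xi|\le L$. Cauchy's estimate gives $|v'|\le C/L$ and $|v|\ge1/2$ on $|\xi|\le3c_0L$, provided $c_0$ is small.

Maximize $\ln|\psi_0|-C_2|\xi|^2/L$ on this disc. By (D1) and $J\le C$, a large $C_2$ forces the maximizer $\xi_0$ to satisfy
$$|\xi_0|<2c_0L,\qquad |\psi_0(\xi_0)|\ge e^{-CL}.$$
Move the origin to $\xi_0$ and write $\psi_*$ for the value of $\psi_0$ there. Maximality gives
$$|\psi_0/\psi_*|\le|e^{\mu\xi}|\,e^{C_2|\xi|^2/L}\quad(|\xi|\le c_0L),\qquad \mu=2C_2\bar\xi_0/L .$$

Pass to a subsequence along which $\mu$ and $v(0)$ converge, and call the limits $\mu$ and $v_0\ne0$. For any fixed small $\eta>0$ and large $r$,
$$|e^{-\mu\xi}\psi_0/\psi_*|\le e^{\eta|\xi|},\qquad|v-v_0|\le\eta\qquad(|\xi|\le L_1:=c\eta L).\tag{D2}$$

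### 3. Lower bound

Conjugating $H/m^2$ by $e^{\lambda\xi}$ gives $T_\lambda=-\partial_\xi^2-2\lambda\partial_\xi+v-\lambda^2$. Put $\Delta=|v_0-\lambda^2|$. If $|u|\le e^{\eta|\xi|}$ on a disc, Cauchy's estimate with radius $1/\eta$ gives
$$|T_\lambda u|\le(\Delta+C\eta)e^{\eta|\xi|}\tag{D3}$$
on the concentric disc whose radius is smaller by $1/\eta$.

**Lemma 2.** *Let $\Delta>0$, and let $u_{n+1}=T_\lambda u_n+e_n$ be holomorphic on $|\xi|\le L_1$. Suppose that*
$$u_0(0)=1,\qquad|u_0|\le e^{\eta|\xi|},\qquad|e_n|\le(C\eta)^{n+1}e^{\eta|\xi|}.$$
*If $\eta$ is small enough, then $\max_{|\xi|\le L_1/2}|u_n|\ge(\Delta/2)^n$ for $n\le c\eta L_1$.*

*Proof.* By (D3), $|u_n|\le C^ne^{\eta|\xi|}$ on $|\xi|\le L_1/2$. Let $U_n$ be the maximum of $|u_n|e^{-2\eta|\xi|}$ on that disc. Then $U_0\ge1$.

Suppose that $U_n\ge(\Delta/2)^n$. The upper bound places the maximizer in $|\xi|\le Cn/\eta\le L_1/4$. At that point, Cauchy's estimate gives $|u_n'|+|u_n''|\le C\eta|u_n|$. Therefore
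$$U_{n+1}\ge(\Delta-C\eta)U_n-(C\eta)^{n+1}\ge(\Delta/2)^{n+1}.\qquad∎$$

There are two cases.

*Case $\mu^2\ne v_0$.* Apply Lemma 2 with $\lambda=\mu$, $e_n=0$ and $u_n=e^{-\mu\xi}f_n/(m^{2n}\psi_*)$.

*Case $\mu^2=v_0$.* For $|\xi|\le L_1/2$ and $n\le\eta L_1/2$, Eqs. (D2) and (D3) give
$$|e^{-\mu\xi}f_n|\le(C\eta m^2)^n|\psi_*|e^{\eta|\xi|}.$$
By (6),
$$|e^{-3\mu\xi}S_n|\le(3C\eta m^2)^n|\psi_*|^3e^{3\eta|\xi|}.$$
Apply Lemma 2, with $3\eta$ and $L_1/2$ in place of $\eta$ and $L_1$, to
$$\lambda=3\mu,\qquad u_n=\frac{e^{-3\mu\xi}h_{n+1}}{m^{2n}\psi_*^3},\qquad e_n=\frac{e^{-3\mu\xi}S_{n+1}}{m^{2n+2}\psi_*^3}.$$
The hypotheses hold because $h_1=\psi_0^3$ and $\Delta=8|v_0|>0$.

In either case, fix $\eta$ and take $n=\lfloor c'L\rfloor$ with a small constant $c'>0$. At some point with $|z|\le r+\varrho$,
$$|f_n|+|h_{n+1}|\ge e^{-CL}(\Delta m^2/2)^n\ge(cm^2)^n,$$
where $c$ is independent of $r$. Equation (D1) bounds the same quantity by $(CL^2/r^2)^n=(Cm^2r^{-2\rho})^n$. These bounds contradict each other as $r\to\infty$. Hence $p\le1$. ∎
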